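# A uniform dimension gap around the Feigenbaum Julia set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dudko and Sutherland proved that the period-doubling Feigenbaum Julia set has Hausdorff dimension less than two. We extend their theorem from one combinatorial type to an uncountable family, with uniform bounds. The Julia set of a real infinitely renormalizable quadratic polynomial has zero area whenever the mean renormalization period is close enough to 2. The periods may be unbounded. If the mean is close to 2 on all long blocks, the upper box dimension is uniformly less than two. The same holds for complex parameters of bounded type. We also prove that the dimension stays bounded away from two along the entire period-doubling cascade.

## 1. Introduction

Let $f_c(z)=z^2+c$, with Julia set $J_c$ and filled Julia set $K_c$. Let $p_1,p_2,\dots$ be the successive relative renormalization periods of $f_c$. The Feigenbaum parameter $c_F=-1.40115\ldots$ is the one with $p_i=2$ for all $i$.

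### Previous results

- Dudko and Sutherland [DS] proved, with computer assistance, that the Julia set of the period-doubling fixed point has Hausdorff dimension less than 2. Equivalently, $\dim_H J_{c_F}<2$.
- Dudko, Gorbovickis and Tucker [DGT] proved $\dim_H J_{c_F}>1.49781$. They record that dimension less than 2 is conjectural for the other real stationary types of period at most 6.
- For sufficiently high primitive combinatorics, zero area is due to Yarrington [Y]. Dimension less than 2, when such combinatorics is also bounded, is due to Avila and Lyubich [AL08].
- Avila and Lyubich also proved the lean/balanced/black-hole trichotomy for periodic combinatorics [AL08]. They constructed complex parameters of bounded type whose Julia sets have positive area [AL22].
- McMullen [Mc00] proved that $\dim_H J_c$ is continuous and less than 2 on $(c_F,1/4]$. Together with [DS], this still allows the dimension to approach 2 as $c\downarrow c_F$.
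- The method of [DS] has recently been adapted to give zero area for the quartic Fibonacci map [Z].

### New results

We measure the departure from period doubling by
$$e(m,n)=\sum_{m<i\le n}(p_i-2).$$

**Theorem 1.** There is an absolute constant $\theta>0$ such that the following holds for every real infinitely renormalizable $f_c$.

(a) If $\liminf_{n\to\infty}\frac{p_1+\dots+p_n}{n}<2+\theta$, then $J_c$ has zero area.

(b) If $e(m,n)\le\theta(n-m)+A$ for all $0\le m<n$, then $\dim_H J_c\le\overline{\dim}_B J_c\le d(A)$, where $d(A)<2$ depends only on $A$.

**Theorem 2.** For each $\bar p$, statements (a) and (b) hold for all complex infinitely renormalizable $f_c$ with $p_i\le\bar p$. Here $\theta$ and $d$ depend also on $\bar p$.

**Theorem 3.** There is $d<2$ such that $\dim_H J_c\le d$ for every $c\in[c_F,1/4]$. The same bound holds at every band-merging parameter, that is, at every iterated period-doubling tuning of $z^2-2$.

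The theorem of [DS] is the case $e\equiv0$ of Theorem 1(b). Nothing is assumed about the non-doubling types beyond their periods. For example, take any real type of period $p$, follow it by at least $(p-2)/\theta$ doublings, and repeat. The resulting Julia set has dimension less than 2. In Theorem 2 the positive-area types of [AL22] may occur with positive frequency. Those examples also show that Theorem 2 needs some hypothesis on the combinatorics. To my knowledge all three theorems are new.

The theorem of [DS] is an input to the proofs. Our constants come from compactness, so we obtain no numerical upper bound for $\dim_H J_{c_F}$. The case of arbitrary real combinatorics remains open.

### Method

We attach to each renormalization a moment $x$ of the derivative at the escape time, with a small exponent $\varepsilon$. For two levels $g$ and $G$ we prove
$$x(g)\le a\,x(G)+O\big(\varepsilon+x(G)^2\big),\qquad \operatorname{area}K(g)\le a\operatorname{area}K(G).$$
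Across a long block of doublings, $a\le1/2$. Across any block, $a$ is at most exponential in the sum of the periods. These inequalities can be composed along a non-periodic or finite sequence of levels.

The idea of a quadratic recursion between levels comes from [AL08]. The passage from Poincaré series to box dimension goes back to Bishop [B].

## 2. Quoted results

We work in one of two classes. The first is $\mathcal C_{\mathbb R}=[-2,1/4]$. The second, $\mathcal C_{\bar p}$, consists of the infinitely renormalizable complex parameters with all $p_i\le\bar p$. Constants $C$, and those implied by $\lesssim$ and $\asymp$, depend only on the class unless stated otherwise. We write $|E|$ for area and $B(z,\rho)$ for a disc.

For $f=f_c$ put $c_j=f^j(0)$ and $q_n=p_1\cdots p_n$. For $n\ge1$ put
$$\sigma_n=c_{q_n},\qquad G_n(z)=\sigma_n^{-1}f^{q_n}(\sigma_nz).$$
We use these only when $f$ is at least $n+1$ times renormalizable. Put $q_0=\sigma_0=1$ and $G_0=f$.

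**(Q1) The fixed point** (see [DS, §§2–3]). The doubling fixed point $F$ is real, even and quadratic-like. It satisfies $F(0)=1$ and $F(z)=-\lambda^{-1}F^2(\lambda z)$, where $\lambda=0.3995\ldots$. Its critical orbit lies in $[-\lambda,1]$, and $F([-\lambda,\lambda])=[F(\lambda),1]$. Also $K(F)\cap\mathbb R=[-\beta,\beta]$ with $1<\beta<F(\lambda)/\lambda$.

**(Q2) Leanness** ([DS], [AL08]). We have $|K(F)|=0$. For large $n$ there are measurable sets $Y_n\subset B(0,C\lambda^n)$ with $|Y_n|\gtrsim\lambda^{2n}$ such that no $F$-orbit visits $Y_n$ twice.

Indeed, by [DS] the map $F$ is in the lean case of the trichotomy. In the notation of [DS, §2.1] this gives $\inf\xi_n>0$, and $Y_n$ is the set of points of $A^n$ that never return to $V^n$.

**(Q3) A priori bounds.** In either class, $G_n$ has a quadratic-like restriction of modulus at least some $\mu>0$ depending only on the class. For $\mathcal C_{\mathbb R}$ see [LvS], [LY], [L02]. For $\mathcal C_{\bar p}$ see [DL]. We also use the following standard forms of these bounds.

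- In $\mathcal C_{\mathbb R}$, $|Df^{q_n}|\le C$ on the central periodic interval of level $n$ [dMvS, Ch. VI].
- In $\mathcal C_{\bar p}$, the postcritical set has bounded geometry ([Mc96]; see also [AL08, §2]). Its pieces of level $n$ are the closures of the sets $\{c_j:j\equiv l \bmod q_n\}$. The diameter of a piece is comparable to that of its parent, and diameters decay uniformly exponentially along nested pieces. The distance from a piece to the other pieces is at least a fixed multiple of its diameter. The piece containing 0 has diameter $\asymp|\sigma_n|$.

In both classes,
$$|c_j|\gtrsim|\sigma_n|\quad\text{if }q_n\nmid j.\tag{1}$$
In the real case this holds because the periodic intervals have disjoint interiors.

**(Q4) Convergence.** The nested period-doubling copies of the Mandelbrot set shrink to $c_F$ [DL]. The renormalizations of maps hybrid equivalent to $f_{c_F}$ converge to $F$, uniformly over maps of modulus at least $\mu$ ([Mc96], [L99]).

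**(Q5) Geometrically finite maps** [Mc00]. Let $c\in(c_F,1/4]$, or let $c$ be a band-merging parameter. Then $\delta(c):=\dim_H J_c$ is less than 2 and equals the critical exponent of the Poincaré series. The set $J_c$ carries a $\delta(c)$-conformal probability measure. The function $\delta$ is continuous on $(c_F,1/4]$.

## 3. Standard levels

Fix a smooth real-symmetric Jordan domain $W\supset K(F)$ such that $F:F^{-1}(W)\to W$ is quadratic-like. Take it close enough to $K(F)$ that
$$\overline W\cap\mathbb R\subset(-F(\lambda)/\lambda,\ F(\lambda)/\lambda),$$
and that convergence to $F$ of germs of modulus at least $\mu$ is uniform on a fixed neighbourhood of $\overline W$.

Given an integer $k$, call a level $n$ **standard** if $n>k$ and $p_i=2$ for $n-k<i\le n+k$.

**Lemma 1.** Given $\eta>0$, the following hold at every standard level $n$ once $k$ is large.

1. $|G_n-F|<\eta$ on a fixed neighbourhood of $\overline W$.
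2. The critical orbit of $G_n$ lies within $\eta$ of $[-\lambda,1]$.
3. If $c_j\in\sigma_nW$, then $q_n\mid j$.

*Proof.* Consider any sequence of maps and standard levels $n$ with $k\to\infty$. For fixed $s$, the germs $G_{n-s}$ lie in a compact family by (Q3). By (Q4) and continuity of straightening, their limits are hybrid equivalent to $f_{c_F}$. Renormalizing $s$ times and letting $s\to\infty$ gives $G_n\to F$. This proves (1). In the same way $G_{n+i}\to F$ for each fixed $i\in\mathbb Z$.

In the real case the critical orbit of $G_n$ lies in $[G_n^2(0),1]$, which gives (2). In $\mathcal C_{\bar p}$, the rescaled pieces of level $n+i$ are uniformly small for large $i$. Each contains one of the points $G_n^l(0)$, $0\le l<2^i$, and these converge to $F^l(0)$. This gives (2) again.

For (3), use inequality (1) to fix $s$ so large that $c_j\notin\sigma_nW$ whenever $q_{n-s}\nmid j$. Any remaining $j$ with $q_n\nmid j$ is an odd multiple of $q_i$ for some $n-s\le i<n$. By parts (1) and (2) at levels $i$ and $i+1$, the point $c_j/\sigma_i$ is close to $[F(\lambda),1]$. So $c_j/\sigma_n$ is close to a real number of modulus at least $F(\lambda)/\lambda$, and lies outside $W$. ∎

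Let $g=G_m$, where $m$ is standard or $m=0$. Put $W_g=W$ in the first case and $W_g=B(0,100)$ in the second. Let $V_g=g^{-1}(W_g)$ and $U_g=g^{-1}(V_g)$, taking the components that contain 0. From now on $g$ means the restriction $V_g\to W_g$. These maps form a precompact family, and
$$K(g)\subset U_g\Subset V_g\Subset W_g$$
with uniform margins. Let $P(g)$ be the closure of the critical orbit.

Fix a non-real repelling periodic point $b$ of $F$ and a small disc $\Delta$ centred at $b$. We always take $k$ so large that, at standard levels, $\Delta\subset U_g$, $\operatorname{dist}(\Delta,P(g))\gtrsim1$, and $g$ has a repelling periodic point close to $b$. The implied constants do not depend on $k$.

For $1\le\delta\le2$ and $N\le\infty$ define
$$\Xi^N_\delta(w)=\sum_{0\le j\le N}\ \sum_{g^j(z)=w}|Dg^j(z)|^{-\delta},\qquad \Xi_\delta=\Xi^\infty_\delta .$$

**Lemma 2.** Every disc of radius $\rho$ contains a point at distance $\gtrsim\rho$ from $P(g)$. If $w,w'\in V_g$ are at distance at least $t$ from $P(g)$, then
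$$\Xi^N_\delta(w)\le C\,(2+|w-w'|/t)^C\,\Xi^N_\delta(w').$$

*Proof.* Inverse branches are univalent on every disc in $W_g\setminus P(g)$. By Koebe's theorem, for finite $N$ the function $\log\Xi_\delta^N$ is Lipschitz, with an absolute constant, in the metric
$$|dz|/\operatorname{dist}(z,P(g)\cup\partial W_g).$$
It therefore suffices to join $w$ to $w'$ by a path of length $O(\log(2+|w-w'|/t))$ in this metric.

In the real case $P(g)\subset\mathbb R$, so the first assertion is clear. By symmetry we may assume that $w,w'$ lie in the closed upper half-plane. If $|w-w'|$ is small, move both points upwards by $|w-w'|$ and join them by a segment.

In $\mathcal C_{\bar p}$, bounded geometry makes $P(g)$ uniformly disconnected. Its complement is therefore a uniform domain [Ma]. This gives the first assertion. It also gives a suitable path of Euclidean length $O(|w-w'|)$ when $|w-w'|$ is small.

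In either case, if $|w-w'|$ is not small, insert a bounded chain of points of $V_g$ at definite distance from $P(g)$. ∎

The same proof applies to $g=F$.

For $z\in V_g\setminus K(g)$, let $\tau(z)=\tau_g(z)$ be the first time the orbit enters $V_g\setminus U_g$. Put
$$D(z)=D_g(z)=|Dg^{\tau(z)}(z)|.$$
For $0<\varepsilon\le1$ and $\delta=2-\varepsilon$ define
$$x_N(g)=\int_{\{\tau\le N\}}(D^\varepsilon-1)^+\,dA .$$
This is finite for finite $N$, and $x_0=0$. By a change of variables,
$$\int_{V_g\setminus U_g}\Xi_\delta^N\,dA=\int_{\{\tau\le N\}}D^\varepsilon\,dA\le|V_g|+x_N(g),
\qquad \int_{V_g\setminus U_g}\Xi_2\,dA\le|V_g|.\tag{2}$$

**Lemma 3.** We have $D(z)\operatorname{dist}(z,K(g))\gtrsim1$, and in particular $D\gtrsim1$. At a standard level, $D(z)\operatorname{dist}(z,K(g))\asymp1$.

*Proof.* The point $w=g^{\tau(z)}(z)$ is the centre of a disc of definite radius in $W_g\setminus K(g)$. Pulling this disc back and applying the one-quarter theorem gives the lower bound.

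At a standard level, join $w$ to the periodic point near $b$, or to its conjugate in the real case, by a path of bounded length in the metric of Lemma 2. The lift starting at $z$ ends in $K(g)$ and has Euclidean length $\lesssim1/D(z)$. ∎

## 4. Comparing two levels

Let $n$ be standard, and let $m<n$ be zero or standard. Write
$$g=G_m,\quad G=G_n,\quad q=q_n/q_m,\quad\sigma=\sigma_n/\sigma_m,\quad r=|\sigma|.$$
Assume that $\sigma W\subset U_g$. By Lemma 1, $\operatorname{dist}(\sigma\Delta,P(g))\gtrsim r$. With $\Xi$ computed for $g$, put
$$\omega=r^2\,\Xi_2(\sigma b).$$

**Lemma 4.** We have $r^{-1}\le C^{\,p_{m+1}+\dots+p_n}$ and $\omega\le C^{\,p_{m+1}+\dots+p_n}$.

*Proof.* In $\mathcal C_{\bar p}$ the bound on $r$ is part of (Q3). In the real case, $G_i''(0)=2\sigma_iDf^{q_i-1}(c)$ has modulus $\asymp1$ for $i=m,n$. Hence
$$r^{-1}\asymp\frac{|Df^{q_n-1}(c)|}{|Df^{q_m-1}(c)|}
=\prod_{m<i\le n}\ \prod_{j=1}^{p_i-1}\big|Df^{q_{i-1}}(c_{jq_{i-1}})\big|,$$
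and every factor is bounded by (Q3). Finally, (2) and Lemma 2 give $\omega\le Cr^{-C}$. ∎

**Proposition 5.** There are a constant $C_0$ depending only on the class, and a constant $H$ depending also on $q$, with the following properties. Put $a=C_0\omega$.

(A) $|K(g)|\le a\,|K(G)|$.

(B) If $N\ge1$, $y=x_{N-1}(G)$ and $H(\varepsilon+y)\le1$, then
$$x_N(g)\le a\,y+H\varepsilon+Hy^2 .$$

It is essential that $C_0$ does not depend on $q$. In the proof, $H$ may increase from line to line. Note that $r\ge1/H$ by Lemma 4.

*Proof.* Put $W'=\sigma W$, $V'=\sigma V_G$, $U'=\sigma U_G$ and $K'=\sigma K(G)$. Then $h=g^q:V'\to W'$ is a rescaled copy of $G$. It has degree two, so $g^{q-l}:g^l(V')\to W'$ is univalent for $0<l<q$. Let $O=\{h^j(0):j\ge0\}\subset K'$.

**Step 1: separation.** There is $\kappa>0$, independent of $q$, such that the $\kappa r$-neighbourhood of $O$ lies in $U'$ and misses $g^l(U')$ for $0<l<q$.

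The inclusion follows from the uniform margins. By Lemma 1(3), $g^l(V')$ misses $O$. The set $g^l(U')$ is the image of $V'\Subset W'$ under the univalent map $W'\to g^l(V')$. So Koebe's theorem gives
$$\operatorname{dist}(g^l(U'),O)\gtrsim\operatorname{diam}g^l(U').$$
Also $g^l(U')$ contains $g^l(0)$, which lies outside $W'$ and hence at distance $\gtrsim r$ from $O$. These two bounds together give $\operatorname{dist}(g^l(U'),O)\gtrsim r$.

**Step 2: an accelerated map with Koebe space.** Define
$$T(w)=\begin{cases}g(w),&w\in U_g\setminus U',\\ h^{\tau_G(w/\sigma)}(w),&w\in U'\setminus K'.\end{cases}$$
A $T$-orbit stops when it reaches $K'$ or $V_g\setminus U_g$. Call $j\ge0$ a *$T$-time* of $z$ if an initial segment of the $T$-orbit of $z$ uses exactly $j$ iterates of $g$.

*Claim.* Let $j$ be a $T$-time of $z$, and suppose $w=g^j(z)\in U_g$. Then the inverse branch of $g^j$ taking $w$ to $z$ is univalent on $B(w,\rho)$, where $\rho\ge1/H$. If $w\in U'$, one can take $\rho\asymp r$.

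Write $z_i=g^i(z)$. Let $B_t$ be the component of $g^{-t}(B(w,\rho))$ containing $z_{j-t}$. If the branch is not univalent, then $0\in B_i$ for some $1\le i\le j$. Choose $t\in\{1,\dots,q\}$ with $t\equiv i\pmod q$. Then $t\le i$, and $B_t$ contains the point $g^{i-t}(0)\in O$.

We can make $\operatorname{diam}B_t$ as small a multiple of $r$ as we wish. In general this is achieved by taking $\rho$ small in terms of $q$, because $t\le q$ and $g$ lies in a precompact family. If $w\in U'$, take $\rho=\kappa_1r$ with $\kappa_1$ small. Then $B(w,\rho)\subset W'$, so $q\mid i$ by Lemma 1(3). Thus $t=q$, and $B_t$ is a component of $h^{-1}(B(w,\rho))$. Its diameter is $\lesssim\sqrt{\kappa_1}\,r$.

Consequently, both $z_{j-t}$ and $h(z_{j-t})$ lie within $\kappa r$ of $O$. By Step 1, both lie in $U'$, and $z_{j-t}\notin g^l(U')$ for $0<l<q$. So $j-t$ is either a $T$-time, or occurs a multiple of $q$ iterates into a $T$-step of the second kind. In either case there is no $T$-time strictly between $j-t$ and $j-t+2q$. This contradicts the choice of $j$ and proves the claim.

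Now define
$$\Theta^N_\delta(w)=\sum|Dg^j(z)|^{-\delta},$$
summed over the pairs $(z,j)$ such that $j\le N$ is a $T$-time of $z$ and $g^j(z)=w$. Choose $w'\in B(w,\rho/2)$ at distance $\gtrsim\rho$ from $P(g)$. The claim and Koebe's theorem give $\Theta_\delta^N(w)\lesssim\Xi_\delta^N(w')$. By Lemma 2 and (2),
$$\sup_{U'}\Theta^N_\delta\le C\,\Xi^N_\delta(\sigma b),\qquad
\sup_{U_g}\Theta_\delta^N\le H(1+x_N(g)),\qquad
\sup_{U_g}\Theta_2^\infty\le H.\tag{3}$$
The first bound also holds for $\delta=2$ and $N=\infty$.

**Step 3: proof of (A).** The integral $\int_{U_g}\Theta_2^\infty\,dA$ equals the integral over $z$ of the number of points of the $T$-orbit of $z$ in $U_g$. By (3) it is finite, so almost every $T$-orbit stops. For $z\in K(g)$, the orbit can stop only in $K'$. Hence
$$|K(g)|\le\int_{K'}\Theta_2^\infty\,dA\le C\,\Xi_2(\sigma b)\,r^2|K(G)|=C\omega|K(G)|.$$

**Step 4: a rough moment bound.** Along the $T$-orbit of an escaping point we have the telescoping identity
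$$D(z)^\varepsilon-1=\sum_i|DT^i(z)|^\varepsilon\big(|T'(T^iz)|^\varepsilon-1\big).$$
Take positive parts, integrate over $\{\tau\le N\}$, and change variables in each term.

On $U_g\setminus U'$ we have $(|T'|^\varepsilon-1)^+\le C\varepsilon$. At an escaping point $w\in U'$ we have $|T'(w)|=D_G(w/\sigma)$ and $\tau_G(w/\sigma)\le\tau_g(w)/q\le\tau_g(w)/2$. Therefore
$$x_N(g)\le C\varepsilon\sup_{U_g}\Theta_\delta^N+r^2\Big(\sup_{U'}\Theta_\delta^N\Big)\,x_{\lfloor N/2\rfloor}(G).\tag{4}$$
By (3), the right side is at most $H(1+x_N(g))(\varepsilon+x_{\lfloor N/2\rfloor}(G))$. Since $x_N(g)$ is finite, we can absorb it on the left. After increasing $H$,
$$x_N(g)\le H\big(\varepsilon+x_{\lfloor N/2\rfloor}(G)\big)\quad\text{whenever the right side is at most }1.\tag{5}$$

**Step 5: the linear coefficient.** There is a closed disc $Y\subset\sigma\Delta$ with $|Y|\ge1/H$ on which $\tau_g$ takes a constant value $t\le H$.

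To see this, fix $q$ and take any limit of pairs $(g,\sigma)$. In the limit, $\sigma\ne0$ and $\sigma\Delta$ contains a repelling periodic point of $g$. It therefore contains escaping points. So it contains a closed disc that some iterate maps into the interior of $V_g\setminus U_g$. This persists for nearby pairs, and compactness gives the uniform bounds.

The sets $g^{-j}(Y)$ are pairwise disjoint. On $g^{-j}(Y)$ we have $|Dg^j|\lesssim D$, because $D\gtrsim1$ on $Y$. Apply Lemma 2 on $\sigma\Delta$, where its constants do not depend on $q$:
$$\begin{aligned}
\Xi_\delta^N(\sigma b)&\le\frac C{|Y|}\int_Y\Xi_\delta^N\,dA
\le\frac C{|Y|}\sum_{j\le N}\int_{g^{-j}(Y)}D^\varepsilon\,dA\\
&\le\frac C{|Y|}\Big(\int_Y\Xi_2\,dA+x_{N+t}(g)\Big)
\le C\,\Xi_2(\sigma b)+H\,x_{N+t}(g).
\end{aligned}\tag{6}$$

If $N\le t$, then $D\le C^t$ on $\{\tau\le N\}$, so $x_N(g)\le H\varepsilon$.

If $N>t$, then $\lfloor(N+t)/2\rfloor\le N-1$. So (5) gives $x_N(g)\le x_{N+t}(g)\le H(\varepsilon+y)\le1$. Substituting (3) and (6) into (4) yields
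$$x_N(g)\le H\varepsilon+\big(C\omega+H(\varepsilon+y)\big)y.$$
This proves (B). ∎

## 5. Period doubling contracts

**Lemma 6.** For every sufficiently large $L$, the following holds once $k\ge L$ is large enough. If $m$ and $n=m+L$ are standard, then $a\le1/2$.

*Proof.* First take $g=F$ and $\sigma=(-\lambda)^L$, and call the resulting quantity $\omega_L$. Remove from the set $Y_L$ of (Q2) a horizontal strip around $\mathbb R$ whose width is a small multiple of $\lambda^L$. The remainder has area $\gtrsim\lambda^{2L}$. On it, $\Xi_2\asymp\Xi_2(\sigma b)$ by Lemma 2. The sets $F^{-j}(Y_L)$ are disjoint, so
$$\omega_L\lesssim\int_{Y_L}\Xi_2\,dA
\le\big|\{z:\text{the }F\text{-orbit of }z\text{ meets }B(0,C\lambda^L)\}\big|.$$
The sets on the right decrease to a subset of $K(F)$, which has zero area. Hence $\omega_L\to0$.

Now fix $L$ and let $g\to F$. Then $\sigma=g^{2^L}(0)\to(-\lambda)^L$. Choose a disc $Y$ for $F$ as in Step 5. It also serves for nearby $g$. Put $X_g=\bigcup_jg^{-j}(Y)$. By Lemma 2,
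$$\omega\asymp r^2|X_g|/|Y|,$$
with constants independent of $L$. For every $N$,
$$X_g\subset g^{-N}(\overline{V_g})\cup\bigcup_{j\le N}g^{-j}(Y).$$
The compact set on the right varies upper semicontinuously with $g$. Thus
$$\limsup_{g\to F}|X_g|\le|X_F|+|F^{-N}(\overline{V_F})|.$$
The last term tends to $|K(F)|=0$ as $N\to\infty$. It follows that $\limsup_{g\to F}\omega\le C\omega_L$.

Take $L$ so large that $C_0C\omega_L<1/2$, and then take $k$ large using Lemma 1. ∎

Fix such $L$ and $k$ from now on. We may also assume that $\sigma W\subset U_g$ whenever $n$ is standard and $n-m\ge L$. Indeed, $|\sigma_n/\sigma_{n-L}|\le2\lambda^L$ for large $k$. The ratio $\sigma_{n-L}/\sigma_m$ is bounded, because it lies on the critical orbit of $g$.

## 6. Proofs of Theorems 1 and 2

Let $n_0=0$, and let $n_1<n_2<\cdots$ be the standard multiples of $L$. Put
$$g_j=G_{n_j},\qquad \ell_j=n_{j+1}-n_j,\qquad e_j=e(n_j,n_{j+1}).$$
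Let $a_j$ be the coefficient of Proposition 5 for the pair $(g_j,g_{j+1})$.

A multiple of $L$ greater than $k$ can fail to be standard only if it lies within $k$ of an index $i$ with $p_i\ne2$. Each such index accounts for at most $3k/L$ multiples. There is no such index in $(n_j-k,n_j+k]$ for $j\ge1$. Consequently
$$\ell_j\le L+3ke_j\quad(j\ge1),\qquad \ell_0\le 2k+3ke_0.\tag{7}$$

If $j\ge1$ and $e_j=0$, then $\ell_j=L$, and $a_j\le1/2$ by Lemma 6. In all cases, Lemma 4 gives $a_j\le C_0C^{2\ell_j+e_j}$. Combining these facts with (7), we find a constant $\Lambda\ge3k$, depending only on the class, such that
$$\log_2a_j\le\Lambda e_j-\ell_j/L\qquad(j\ge1).$$
The same holds for $j=0$ with an extra summand $\Lambda$. Thus
$$\log_2(a_i\cdots a_{j-1})\le\Lambda+\Lambda\,e(n_i,n_j)-\frac{n_j-n_i}L.\tag{8}$$
Set
$$\theta=\frac1{4L\Lambda}.$$

**Zero area.** Under either hypothesis, (a) or (b), we have $e(0,n)\le\theta n+O(1)$ for infinitely many $n$. For such an $n$, let $n_j$ be the last of our levels with $n_j\le n-k$. The count used for (7) gives
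$$n-n_j\le3k+3k\,e(0,n)\le n/4+O(1).$$
In particular, the sequence $(n_j)$ is infinite. By Proposition 5(A) and (8),
$$|K_c|\le a_0\cdots a_{j-1}|W|\le2^{-n/(2L)+O(1)}.$$
Letting $n\to\infty$ gives $|K_c|=0$. This proves (a).

**Dimension.** Assume the hypothesis of (b). Then (7) gives $\ell_j\le2k+\ell_j/4+3kA$. So $\ell_j$, $e_j$ and the periods $q_{n_{j+1}}/q_{n_j}$ are bounded in terms of $A$. A single constant $H$ therefore serves in Proposition 5 for all $j$.

By (8),
$$a_i\cdots a_{j-1}\le2^{\Lambda(1+A)}\,2^{-3(j-i)/4}.$$
Hence the numbers
$$s_i=1+a_i+a_ia_{i+1}+\cdots$$
are bounded by some $s_*=s_*(A)$. They satisfy $s_i=1+a_is_{i+1}$. Choose $\varepsilon>0$, depending only on $A$ and the class, such that
$$H(\varepsilon+2H\varepsilon s_*)\le1,\qquad(2H\varepsilon s_*)^2\le\varepsilon.$$
We claim that
$$x_N(g_i)\le2H\varepsilon s_i\qquad\text{for all }i\text{ and }N.\tag{9}$$
We use induction on $N$, simultaneously for all $i$. The case $N=0$ is trivial. If (9) holds for $N-1$, then Proposition 5(B) gives
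$$x_N(g_i)\le2H\varepsilon a_is_{i+1}+H\varepsilon+H\varepsilon=2H\varepsilon s_i.$$

Take $i=0$ and let $N\to\infty$. By Lemma 3,
$$\int_{V_f\setminus K_c}\operatorname{dist}(z,K_c)^{-\varepsilon}\,dA<\infty.$$
Since $|K_c|=0$, the $t$-neighbourhood of $J_c=K_c$ has area $O(t^\varepsilon)$. Therefore $\overline{\dim}_BJ_c\le2-\varepsilon$. This proves (b) in both classes. ∎

## 7. Proof of Theorem 3

The sequence of levels is now finite, so we need an estimate at its last term. That estimate must be uniform across parabolic parameters.

**Lemma 7.** Let $I$ be the union of a compact subinterval of $(c_F,-3/4]$ and finitely many band-merging parameters other than $-2$. There are $C_I,\gamma>0$ such that
$$|\{z:0<\operatorname{dist}(z,K_c)<t\}|\le C_It^\gamma\qquad(c\in I,\ 0<t<1).$$

*Proof.* Constants in this proof may depend on $I$. By (Q5), choose $\delta$ with $\max_I\delta(c)<\delta<2$. By compactness, it suffices to treat $c\in I$ near a given $c_*\in I$.

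Choose a small disc $B$, centred at a non-real point of $J_{c_*}$, whose double lies in the upper half-plane. Some iterate of $f_{c_*}$ maps $B$ over $\overline{B(0,3)}$. For nearby $c$, the same iterate of $f_c$ maps $B$ over $J_c$. So the conformal probability measure $\nu_c$ satisfies $\nu_c(B)\gtrsim1$. Choose also a disc $Y\subset B$, with centre $w$, on which the escape time is constant for all nearby $c$.

Consider the inverse branches $\varphi$ of iterates of $f_c$ on the upper half-plane that satisfy $\rho\le|\varphi'(w)|<2\rho$. By Koebe's theorem,
$$\operatorname{diam}\varphi(B)\lesssim\rho,\qquad|\varphi(Y)|\gtrsim\rho^2,\qquad\nu_c(\varphi(B))\gtrsim\rho^{\delta(c)}.$$
The sets $\varphi(Y)$ are disjoint, so the sets $\varphi(B)$ have bounded overlap. Hence there are $O(\rho^{-\delta(c)})$ such branches. There are none for large $\rho$, because all the sets $\varphi(Y)$ lie in a fixed bounded set.

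Summing over dyadic $\rho$ gives $\Xi_\delta(w)\lesssim1$. By Lemma 2, formula (2) and Lemma 3,
$$\int_{V_f\setminus K_c}\operatorname{dist}(z,K_c)^{\delta-2}\,dA\lesssim1.$$
This gives the lemma with $\gamma=2-\delta$. ∎

Let $c\ne c_F$ be a parameter as in Theorem 3, close to $c_F$. Then $f_c$ is finitely renormalizable, and all its renormalizations are doublings. Define the levels $n_0<\dots<n_J$ as in Section 6. The periods $q_{n_{j+1}}/q_{n_j}$ and the coefficient $a_0$ are uniformly bounded, and $a_j\le1/2$ for $1\le j<J$.

The last map $g_J$ admits between $k$ and $k+L$ further renormalizations. It is therefore hybrid equivalent to some $f_{c'}$, where $c'$ lies in a fixed set $I$ as in Lemma 7. Since $g_J$ is close to $F$, the conjugacy can be taken from a fixed compact family of quasiconformal homeomorphisms of the plane. On bounded sets, these maps and their inverses are uniformly Hölder and distort area by at most a fixed power [As]. Lemma 7 thus gives
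$$|\{z\in V_{g_J}:0<\operatorname{dist}(z,K(g_J))<t\}|\le Ct^{\gamma'}$$
with uniform $C$ and $\gamma'>0$.

By the upper bound in Lemma 3, $\int D_{g_J}^{\varepsilon_1}\,dA\le C$ for a uniform $\varepsilon_1>0$. For $0<\varepsilon\le\varepsilon_1$, convexity gives
$$(D^\varepsilon-1)^+\le(\varepsilon/\varepsilon_1)(D^{\varepsilon_1}-1)^+.$$
Therefore $x_N(g_J)\le2H\varepsilon s_J$ for all $N$, with a uniform constant $s_J$.

Define $s_i=1+a_is_{i+1}$ for $i<J$. These numbers are bounded independently of $c$ and $J$. The induction that proved (9) now applies with one value of $\varepsilon>0$ for all such $c$. It gives $\int D_{f_c}^\varepsilon\,dA<\infty$. By (2) and Lemma 2, the Poincaré series of $f_c$ converges at exponent $2-\varepsilon$. By (Q5),
$$\dim_HJ_c\le2-\varepsilon.$$

The remaining parameters are $c_F$, a compact subinterval of $(c_F,1/4]$, and finitely many band-merging parameters. Theorem 1 and (Q5) cover these. ∎
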